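\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Nonlinear diffusion of interacting Newtonian particles\\ in a periodic chaotic medium}
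\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ Newtonian particles which interact through a Kac potential and move on a periodic manifold with Anosov geodesic flow, for instance a triply periodic minimal surface of $\R^3$. The dynamics is Hamiltonian and only the initial directions of motion are random. Under a diffusive change of scale, we prove that the distribution of positions and kinetic energies converges to the solution of a nonlinear irreversible diffusion equation, the spherical harmonics expansion (SHE) model with self-consistent field. The limit is taken in one step, has a polynomial rate, and holds at fixed density in three dimensions. It is valid as long as an explicit macroscopic lower bound on the kinetic energies stays positive, which is the case for all times if the potential is weak enough. We also show that the instantaneous microscopic current obeys the laws of Fick and Ohm. The proof is a Hilbert expansion of the BBGKY hierarchy in which the geodesic vector field takes the place of the collision operator. It rests on a regularity estimate for the marginals which is uniform in time and in $N$.
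\end{abstract}

\section{Introduction}

The transport of mass, charge or heat is described by irreversible diffusion equations, although the particles which carry these quantities obey reversible laws. Deducing the former from the latter is a long-standing problem of statistical mechanics, surveyed in Refs.~\cite{BLR,Spohn}. The best understood mechanical model is the periodic Lorentz gas, for which Bunimovich and Sinai \cite{BS} proved convergence to Brownian motion. Its smooth counterpart is the geodesic motion on a periodic manifold of negative curvature. In both cases the medium makes each trajectory chaotic. The particles are independent, so that the macroscopic equation is linear.

The effect of a force has been studied for a single particle in a prescribed field. Chernov, Eyink, Lebowitz and Sinai \cite{CELS} proved Ohm's law in the presence of a thermostat, and Chernov and Dolgopyat \cite{CD} described the Hamiltonian motion in a constant field. In a conductor, however, the field is created by the carriers themselves. The standard macroscopic model for carriers which are scattered elastically is the spherical harmonics expansion (SHE) model, a diffusion equation in position and energy. It is obtained from a Boltzmann equation (see Ref.~\cite{BD}), in which irreversibility is already present. Nonlinear diffusion equations with a self-consistent field have also been derived from particle systems with a Kac potential \cite{GL}, but these systems are stochastic.

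Much less is known for deterministic interacting particles. Deng, Hani and Ma \cite{DHM} derived fluid equations from hard spheres by way of the Boltzmann equation, in a regime where the volume fraction vanishes. Dolgopyat and Liverani \cite{DL} considered a fixed number of weakly coupled geodesic flows and obtained a stochastic differential equation for their energies. They left open the passage to a macroscopic equation. Canestrari, Liverani and Olla \cite{CLO} derived the heat equation for a harmonic chain submitted to external chaotic forces. At the mean-field level, Chaubet, Han-Kwan and Rivi\`ere \cite{CHR} proved that small solutions of the Vlasov equation on a compact Anosov manifold relax to equilibrium, provided that they vanish near zero velocity. Ref.~\cite{BLS} treats globally coupled Anosov maps. These last two works involve no large spatial scale.

Here we derive the SHE model with self-consistent field from Newton's equations. The system is isolated, and no noise or thermostat is added. If $\eps$ denotes the ratio of the period of the medium to the size of the system, times are of order $\eps^{-2}$ and the number of particles is only required to satisfy $N\eps^2\to\infty$. This includes a fixed density in three dimensions. To our knowledge, it is the first derivation of a nonlinear dissipative transport equation from an isolated Hamiltonian system at fixed density. The result has two limitations. The interaction is smooth and of long range, so that we do not obtain local thermal equilibrium or Fourier's law. Also, as in Ref.~\cite{CHR}, the velocities must stay away from zero.

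One cannot pass through the Vlasov equation. The usual mean-field estimate \cite{Dob} holds up to times of order $\log N$, while at fixed density we need times of order $N^{2/3}$. We work instead on the BBGKY hierarchy, where we perform a Hilbert expansion. The operator to be inverted is the geodesic vector field. Its inverse produces distributions, and the difficulty is to integrate them against the marginals of the particle system. We show that the marginals are smooth in the directions where these distributions are singular, uniformly in time and in $N$. To this end we construct a variation of all the initial directions which moves one particle in an unstable direction and each of the others by $O(1/N)$.

Several ingredients come from earlier work. The replacement of a collision operator by a mixing dynamics in a diffusion approximation is found in Ref.~\cite{BGC}, for a linear model. Regularity along unstable directions underlies the method of standard pairs \cite{Dol}, and its formulation with cones of frequencies comes from the theory of anisotropic spaces \cite{BT,FS}. Estimates which do not depend on the number of coupled units go back to Ref.~\cite{PS} for chains of hyperbolic maps, and are proved in Ref.~\cite{ETT} for coupled expanding maps. The device of modifying the dynamics at low energies, and then showing that the modification is not felt, is used in Ref.~\cite{DL}.

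Section~\ref{sec:model} describes the medium and the particle system. Section~\ref{sec:main} contains the macroscopic model, the convergence result (Theorem~\ref{th:main}) and a discussion of both. The proof occupies Section~\ref{sec:proof}, and Section~\ref{sec:summary} lists some open questions. The existence theory for the macroscopic model is completed in the Appendix.

\section{Modelling framework}
\label{sec:model}

\subsection{The medium}

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$. The points of its unit tangent bundle $SM$ are written $\zeta=(x,\omega)$. We denote by $g_t$ the geodesic flow on $SM$, by $X$ its generator, and by $\langle\cdot\rangle$ the average with respect to the Liouville probability measure. We assume that $g_t$ is Anosov. This means that there is a continuous invariant splitting $T(SM)=\cE^u\oplus\R X\oplus\cE^s$, where $\cE^s$ is exponentially contracted in the future and $\cE^u$ in the past. We use two known consequences of this assumption.
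\begin{itemize}
\item[(A1)] The tangent spaces of the spheres $S_xM$ are complementary both to $\R X\oplus\cE^s$ and to $\R X\oplus\cE^u$ (Klingenberg \cite{Kl}; see also Ref.~\cite{Pa}).
\item[(A2)] There are $C,\gamma_0>0$ such that
$|\langle (A\circ g_t)B\rangle-\langle A\rangle\langle B\rangle|\le Ce^{-\gamma_0|t|}\|A\|_{C^1}\|B\|_{C^1}$
for all $A,B\in C^1(SM)$ (Liverani \cite{Li}).
\end{itemize}

The medium is a connected covering $\Sigma\to M$ with group $\Z^d$, together with a smooth map $\iota:\Sigma\to\R^d$ such that $\iota(x+k)=\iota(x)+k$ for $k\in\Z^d$. The main example is a $\Z^3$-periodic minimal surface $\Sigma\subset\R^3$, such as the Schwarz P surface or the gyroid, $\iota$ being the inclusion. Its curvature is negative outside isolated points, so that the geodesic flow of $\Sigma/\Z^3$ is Anosov \cite{DP,Eb}.

The function $a(x,\omega)=d\iota_x(\omega)\in\R^d$ is well defined on $SM$. It is odd in $\omega$, hence $\langle a\rangle=0$. We introduce its correlation matrix and the Green--Kubo matrix
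\begin{equation}\label{eq:GK}
\Gamma(r)=\langle (a\circ g_r)\otimes a\rangle,\qquad D=\int_0^\infty\Gamma(r)\,dr .
\end{equation}

\begin{lemma}[Properties of $D$]\label{lem:D}
The matrices $\Gamma(r)$ and $D$ are symmetric, and $D$ is positive definite.
\end{lemma}

\begin{proof}
The change $\omega\to-\omega$ gives $\Gamma(r)=\Gamma(-r)$, and invariance of the measure gives $\Gamma(-r)=\Gamma(r)^T$. For $\xi\in\R^d$, (A2) yields
$\langle(\int_0^t\xi\cdot a\circ g_r\,dr)^2\rangle=2t\,\xi\cdot D\xi+O(1)$. So $\xi\cdot D\xi\ge0$, and in case of equality $\xi\cdot a$ is a coboundary in $L^2$. By Liv\v{s}ic's regularity theorem \cite{Liv} it is then a continuous coboundary, and its integral over each closed geodesic is zero. For each $k\in\Z^d\setminus\{0\}$, some closed geodesic lifts to a path from a point $x$ to $x+k$. The corresponding integral is $\xi\cdot k$. Hence $\xi=0$.
\end{proof}

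\subsection{The particle model}

Let $L$ be a positive integer and $\eps=1/L$. The particles move on $\Sigma_L=\Sigma/L\Z^d$. A point $x\in\Sigma_L$ has the macroscopic position $q=\eps\iota(x)$ in $\T^d=\R^d/\Z^d$. Given an even potential $V\in C^\infty(\T^d)$, we consider the mechanical system with energy
\begin{equation}\label{eq:H}
\sum_{i=1}^N\frac12|\dot x_i|^2+\frac1N\sum_{i<j}V(q_i-q_j).
\end{equation}
When $N$ is proportional to the volume $L^d$, the interaction has range $\eps^{-1}$ and strength $\eps^d$, which is Kac's scaling.

Let $e_i=\frac12|\dot x_i|^2$ and $v(e)=\sqrt{2e}$. As long as $e_i>0$, we write $\dot x_i=v(e_i)\omega_i$ and we call $\zeta_i$ the projection of $(x_i,\omega_i)$ on $SM$. With $K=-\nabla V$, Newton's equations read
\begin{equation}\label{eq:newton}
\left\{
\begin{aligned}
&\dot q_i=\eps\,v(e_i)\,a(\zeta_i),\qquad \dot e_i=\eps\,v(e_i)\,E_i\cdot a(\zeta_i),\\
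&\dot\zeta_i=v(e_i)\,X(\zeta_i)+\eps\,v'(e_i)\,\nabla_\omega(E_i\cdot a)(\zeta_i),\qquad
E_i=\frac1N\sum_{j=1}^NK(q_i-q_j).
\end{aligned}
\right.
\end{equation}
Here $\nabla_\omega$ is the gradient on the sphere $S_xM$, and we have used $v'=1/v$ and $K(0)=0$.

The initial positions $x_i(0)$ and energies $e_i(0)$ are deterministic. The initial directions $\omega_i(0)$ are independent and uniformly distributed. This is the only source of randomness.

\section{The main result: macroscopic model}
\label{sec:main}

\subsection{Diffusive rescaling}

Since $\langle a\rangle=0$, no transport is expected at times of order $\eps^{-1}$. We therefore use the time variable $\tau=\eps^2t$. Writing $y_i=(q_i,e_i)$, we define the empirical measure and the empirical current by
\[
F^N_\tau(\psi)=\frac1N\sum_{i=1}^N\psi(y_i),\qquad
J^N_\tau(\varphi)=\frac1N\sum_{i=1}^N\varphi(y_i)\cdot\frac{dq_i}{d\tau},
\]
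for test functions $\psi$ and $\varphi$ with values in $\R$ and $\R^d$. Each velocity $dq_i/d\tau$ is of order $\eps^{-1}$. We denote by $\|\cdot\|_{-k}$ the norm dual to the $C^k$ norm.

To a probability measure $F$ in the variables $(q,e)$ we associate
\[
\Phi_F(q)=\int V(q-q')\,dF(q',e'),\qquad E_F=-\nabla\Phi_F,\qquad \tn_F=\nabla_q+E_F\,\partial_e .
\]
The first line of \eqref{eq:newton} gives the exact continuity equation
\begin{equation}\label{eq:cont}
\frac{d}{d\tau}F^N_\tau(\psi)=J^N_\tau\big(\tn_{F^N_\tau}\psi\big).
\end{equation}
The problem is to express the current in terms of $F^N_\tau$.

\subsection{Statement of the main result}

Let $\rho=v^{n-2}$ be the density of states. We set
\begin{equation}\label{eq:J}
J_F(\varphi)=F\big(\rho^{-1}\,\tn_F\cdot(\rho\,v\,D\varphi)\big),\qquad
\cG_F\psi=\rho^{-1}\,\tn_F\cdot\big(\rho\,v\,D\,\tn_F\psi\big).
\end{equation}
The macroscopic model is
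\begin{equation}\label{eq:weak}
\frac{d}{d\tau}F_\tau(\psi)=J_{F_\tau}\big(\tn_{F_\tau}\psi\big)=F_\tau(\cG_{F_\tau}\psi)\qquad\text{for all smooth }\psi .
\end{equation}
When $F_\tau=f(\tau,q,e)\,\rho(e)\,dq\,de$, this is the SHE system
\begin{equation}\label{eq:SHE}
\left\{
\begin{aligned}
&\rho\,\partial_\tau f+(\nabla_q+E\,\partial_e)\cdot J=0,\\
&J=-\rho\,v\,D\,(\nabla_qf+E\,\partial_ef),\\
&E=-\nabla V*\textstyle\int f\rho\,de .
\end{aligned}
\right.
\end{equation}
By a solution we mean a weakly continuous family of probability measures which satisfies \eqref{eq:weak} and which, on each compact time interval, is supported in a compact subset of $\T^d\times(0,\infty)$. We write $\Phi(\tau,q)=\Phi_{F_\tau}(q)$.

We assume that the initial total energies lie above the potential barrier. More precisely, $F_0$ is supported in the set
\begin{equation}\label{eq:init}
\{(q,e):\ h_-\le e+\Phi_{F_0}(q)\le h_+\},\qquad\text{where }h_->\max\Phi_{F_0}.
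\end{equation}
We then define
\[
\underline e(\tau)=h_-+\int_0^\tau\min_q\partial_s\Phi\,ds-\max_q\Phi(\tau,q),\qquad
\overline e(\tau)=h_++\int_0^\tau\max_q\partial_s\Phi\,ds-\min_q\Phi(\tau,q).
\]
The following proposition is proved in the Appendix.

\begin{proposition}[Solutions of the macroscopic model]\label{prop:exist}
(i) There is a maximal time $\tau_c\in(0,\infty]$ such that \eqref{eq:weak} has a solution on $[0,\tau_c)$ with initial value $F_0$ and $\underline e>0$. This solution is unique, and $F_\tau$ is supported in $\{\underline e(\tau)\le e\le\overline e(\tau)\}$. If $\tau_c<\infty$, then $\liminf_{\tau\to\tau_c}\underline e(\tau)=0$.

(ii) Given $V_0$ and $0<h_-\le h_+$, there is $\beta_0>0$ such that $\tau_c=\infty$ whenever $V=\beta V_0$ with $|\beta|\le\beta_0$.
\end{proposition}

\begin{theorem}[Macroscopic limit]\label{th:main}
Let $V\in C^\infty(\T^d)$ be even, let $F$ be the solution given by Proposition~\ref{prop:exist}, and let $\tau_*<\tau_c$ and $\eta>0$. There exist an integer $k$ and a constant $C$ with the following property. Suppose that $N\ge\eps^{-2}$ and that all the points $(q_i(0),e_i(0))$ belong to the set \eqref{eq:init}. Put
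\[
\theta=\|F^N_0-F_0\|_{-k}+\eps^{\frac12-\eta}+\frac1{\eps\sqrt N}.
\]
Then the mechanical system \eqref{eq:H} satisfies, for all $\kappa\in(0,1]$,
\begin{equation}\label{eq:main}
\mathbb P\Big(\sup_{\tau\le\tau_*}\|F^N_\tau-F_\tau\|_{-k}+\int_0^{\tau_*}\|J^N_\tau-J_{F_\tau}\|_{-k-1}\,d\tau>\kappa\Big)\le\frac{C\,\theta^2}{\kappa^2}.
\end{equation}
In particular, if $\eps\to0$, $N\eps^2\to\infty$ and $F^N_0\to F_0$ weakly, the empirical measure and the empirical current converge in probability to $F$ and $J_F$.
\end{theorem}

\begin{remark}
At fixed density, $N$ is proportional to $\eps^{-d}$, and $N\eps^2\to\infty$ as soon as $d\ge3$. There is no upper bound on $N$.
\end{remark}

\subsection{Comments on System \eqref{eq:SHE}}

The second equation of \eqref{eq:SHE} is the sum of Fick's law and Ohm's law at each energy. The same matrix $D$ appears in both terms, which is the Einstein relation. Indeed, in a range of energies where $f$ is proportional to $\exp(-e/\vartheta)$, the current is $-\rho vD(\nabla_qf-fE/\vartheta)$. The field also enters quadratically, through a diffusion in energy with coefficient $vE\cdot DE$, which accounts for Joule heating. In \eqref{eq:main} the norm stands inside the time integral. So the constitutive law holds for the instantaneous current, without averaging in time.

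Since $\tn_F(e+\Phi_F)=0$, the total energy $F_\tau(e)+\frac12F_\tau(\Phi)$ is conserved, as it is for the particles. On the other hand, the model is irreversible. For a smooth solution and a smooth convex function $S$ with $S(0)=0$, an integration by parts gives
\[
\frac{d}{d\tau}\int S(f)\,\rho\,dq\,de=-\int S''(f)\;\tn f\cdot D\,\tn f\;\rho\,v\,dq\,de\le0 .
\]
The direction of time is selected by the independence of the initial directions. This independence is lost at later times. What remains of it is the regularity property of Proposition~\ref{prop:reg} below, which distinguishes unstable from stable directions.

No smallness of $V$ is needed in Theorem~\ref{th:main} beyond \eqref{eq:init}. The restriction $\tau_*<\tau_c$ has a mechanical reason. For a particle with kinetic energy of order $\eps$, the force is not a perturbation of the geodesic motion, and hyperbolicity may be lost.

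\section{Proof of the main result (Th.~\ref{th:main})}
\label{sec:proof}

Constants never depend on $N$, $\eps$, $t$, or the initial positions and energies. We may assume that $\eps$ is small, since otherwise \eqref{eq:main} is trivial.

\subsection{Preliminaries: modified dynamics and splitting of the phase space}
\label{sec:prelim}

We fix a compact interval $I\subset(0,\infty)$ whose interior contains $[\underline e(\tau),\overline e(\tau)]$ for all $\tau\le\tau_*$. We replace $v$ by a smooth positive periodic function on $\R$ which equals $\sqrt{2e}$ near $I$. We keep the equations \eqref{eq:newton}, the formulas \eqref{eq:J} and the relation $\rho=v^{n-2}$. Until the last step of the proof we only consider this modified system, for which \eqref{eq:cont} is still true.

The energy may now be seen as a point of a circle $\T_e$. The one-particle phase space is the closed manifold
\[
P=\T^d\times\T_e\times SM,\qquad z=(y,\zeta)=(q,e,\zeta),
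\]
whose dimension we denote by $\nu$. Particle $i$ follows the vector field $\cX+\eps\cL_{E_i}$, where
\[
\cX=v(e)X,\qquad \cL_E=v\,a\cdot(\nabla_q+E\,\partial_e)+v'\,\nabla_\omega(E\cdot a).
\]
For a function $B$ on $P$, $\langle B\rangle$ is its average in $\zeta$. We call $B$ \emph{slow} if $B=\langle B\rangle$ and \emph{centred} if $\langle B\rangle=0$. Since $a$ is linear in $\omega$, we have $\Delta_\omega a=-(n-1)a$. An integration by parts on the spheres then gives, for $E\in\R^d$,
\begin{equation}\label{eq:avL}
\langle\cL_EB\rangle=\rho^{-1}(\nabla_q+E\,\partial_e)\cdot\big(\rho\,v\,\langle aB\rangle\big).
\end{equation}

Let $\nabla$ be a connection on $TP$ with torsion $\mathsf T$. For a vector field $Z$ we set $\sA_Zw=\nabla_wZ+\mathsf T(Z,w)$. Equivalently, $\sA_Zw=\nabla_Zw-[Z,w]$. The linearized flow of $Z$ is given by $\nabla_sw=\sA_Zw$, where $s$ is the time. Let $\cE^0$ be the bundle spanned by $X$, $\partial_e$ and $\partial_{q^1},\dots,\partial_{q^d}$.

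\begin{lemma}[Smooth splitting]\label{lem:split}
There are $\lambda>0$ and $C_0\ge1$ such that the following holds for every $\delta>0$. There exist smooth subbundles $\cE^\pm\subset T(SM)$, a smooth metric for which $TP=\cE^+\oplus\cE^0\oplus\cE^-$ is orthogonal, and a metric connection preserving the three summands, such that:
\begin{itemize}
\item[(i)] the diagonal blocks $\sA_\cX^{++}$ and $-\sA_\cX^{--}$ have symmetric parts at least $\lambda$, and all the other blocks of $\sA_\cX$ have norm at most $\delta$;
\item[(ii)] each tangent space of a sphere $S_xM$ is the graph of a linear map $\cE^+\to\cE^0\oplus\cE^-$ of norm at most $C_0$, and likewise with $\cE^+$ and $\cE^-$ exchanged.
\end{itemize}
\end{lemma}

\begin{proof}
On $\cE^u\oplus\cE^s$, which is the smooth contact distribution, we use the continuous metric
$\int_0^{t_1}(|Dg_{-s}w^u|^2+|Dg_sw^s|^2)\,ds$. For $t_1$ large, its Lie derivative along $X$ is continuous, positive definite on $\cE^u$ and negative definite on $\cE^s$. The projections $\pi^u,\pi^s$ have zero Lie derivative.

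A continuous tensor with continuous Lie derivative can be approximated uniformly, together with this derivative, by smooth tensors. It suffices to take a smooth approximation with error $h^2$ and to average it along the flow over a short time $h$. We apply this to the metric and to $\pi^u-\pi^s$. We define $\cE^\pm$ as the spectral subspaces of the second approximation for the eigenvalues near $\pm1$, and we make them orthogonal. On $\cE^0$ we declare the frame $(X,\delta'\partial_e,\partial_q)$ to be orthonormal and parallel, with $\delta'$ small. On $\cE^\pm$ we take any metric connections.

The symmetric part of $\sA_\cX$ is half the Lie derivative of the metric, and its off-diagonal blocks are given by the Lie derivatives of the projections. On the frame of $\cE^0$, its only nonzero value is $\sA_\cX(\delta'\partial_e)=\delta'v'X$. This proves (i). Statement (ii) follows from (A1) and compactness.
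\end{proof}

\subsection{Variation of a single particle}

Once the initial positions and energies are fixed, the initial configuration is uniformly distributed on a product $\mathcal S$ of $N$ spheres. We regard each $z_j(s)$ as a map from $\mathcal S$ to $P$. For a vector field $U$ on $\mathcal S$, we write $z_j'(s)$ for the derivative of $z_j(s)$ along $U$, $\nabla_U$ for the covariant derivative along $U$, and $\dv U$ for the divergence with respect to the uniform measure.

\begin{lemma}[Uniform control of the variation]\label{lem:var}
If $\delta$ is small enough, there are $\eps_0,t_0>0$ with the following property. Let $N\ge1$, $0\le\eps\le\eps_0$, $t\ge t_0$, and let $u$ be a smooth section of $\cE^+$. Then there is a smooth vector field $U$ on $\mathcal S$ such that
\begin{gather}
|z_1'(t)-u(z_1(t))|+\sum_{j\ge2}|z_j'(t)|\le\tfrac1{10}\,|u(z_1(t))|,\label{eq:var1}\\
\sup_{0\le s\le t}\ \sum_{j=1}^N|\nabla_U^kz_j'(s)|+|U^k\dv U|\le C_k\qquad\text{for all }k\ge0.\label{eq:var2}
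\end{gather}
The constant $C_k$ depends on $u$ through finitely many derivatives. For $\eps=0$, the same holds for the reversed flow and sections of $\cE^-$.
\end{lemma}

\begin{proof}
\emph{Step 1: weights.} The linearization of the $N$-particle flow is $\nabla_sw=\sA w$, where $\sA$ is an $N\times N$ block matrix of the form
\begin{equation}\label{eq:A}
\sA_{ij}=\delta_{ij}\Big(\sA_\cX(z_i)+\frac\eps N\sum_{l=1}^N\mathsf a(z_i,z_l)\Big)+\frac\eps N\,\mathsf b(z_i,z_j).
\end{equation}
Here $\mathsf a$ and $\mathsf b$ are fixed smooth tensors. We use the weights
\[
\sigma_{ij}=\delta_{ij}+\frac1N,\qquad \bar\sigma_{ij}=\delta_{i1}\delta_{j1}+\frac1N .
\]
Entry by entry, the matrix products satisfy $\sigma\sigma\le3\sigma$, $\sigma\bar\sigma\le3\bar\sigma$ and $\bar\sigma\sigma\le3\bar\sigma$. Moreover
\begin{equation}\label{eq:sum}
\bar\sigma\le\sigma,\qquad \bar\sigma_{jj}=\sigma_{j1},\qquad\sum_j\sigma_{j1}=2 .
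\end{equation}
For block matrices and vectors we set
\[
\|\Xi\|_\sigma=\max_{i,j}\frac{|\Xi_{ij}|}{\sigma_{ij}},\qquad
\|\Xi\|_{\bar\sigma}=\max_{i,j}\frac{|\Xi_{ij}|}{\bar\sigma_{ij}},\qquad
\|w\|_\sigma=\max_j\frac{|w_j|}{\sigma_{j1}}.
\]
After $\delta$ has been chosen, we take $\eps_0$ so small that the terms of \eqref{eq:A} containing $\eps$ have $\sigma$-norm at most $\delta$.

\emph{Step 2: the image of $\mathcal S$.} We use the superscript $c$ for $\cE^0\oplus\cE^-$. At time $0$, the tangent space of $\mathcal S$ is the graph of a block diagonal map $\Theta(0)$ from $\bigoplus_j\cE^+$ to $\bigoplus_j\cE^c$. Its $j$th block is a smooth function of $z_j(0)$, and $\|\Theta(0)\|_\sigma\le C_0$. The image of this space at time $s$ is the graph of $\Theta(s)$, as long as the solution of
\begin{equation}\label{eq:ric}
\nabla_s\Theta=\sA^{c+}+\sA^{cc}\Theta-\Theta\,\sM,\qquad \sM=\sA^{++}+\sA^{+c}\Theta,
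\end{equation}
stays bounded. Up to terms of $\sigma$-norm $O(\delta(1+\|\Theta\|_\sigma)^2)$, the right-hand side multiplies $\Theta_{ij}$ by $\sA_\cX^{--}(z_i)$ on the left and by $-\sA_\cX^{++}(z_j)$ on the right. The first operation does not increase the norm, and the second one decreases it at the rate $\lambda$. Therefore, with an absolute constant $C$,
\[
\frac{d^+}{ds}\|\Theta\|_\sigma\le-\lambda\|\Theta\|_\sigma+C\delta\,(1+\|\Theta\|_\sigma)^2 .
\]
For $\delta$ small, it follows that $\|\Theta(s)\|_\sigma\le C_0$ for all $s\ge0$, and that $\|\Theta(s)\|_\sigma\le\frac1{20}$ for $s$ larger than some $t_0$. Decreasing $\delta$ if necessary, the same argument gives two further facts:
\begin{itemize}
\item[(a)] the equation $\nabla_s\Xi=(\sA^{cc}-\Theta\sA^{+c})\Xi-\Xi\,\sM$ contracts $\|\Xi\|_{\bar\sigma}$ at the rate $\lambda/2$ forward in time;
\item[(b)] the equation $\nabla_sw=\sM w$ contracts $\|w\|_\sigma$ at the rate $\lambda/2$ backward in time.
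\end{itemize}

For any vector field on $\mathcal S$, the vector $z'=(z_j')_j$ has the form $w+\Theta w$, where $w\in\bigoplus_j\cE^+$ solves $\nabla_sw=\sM w$. We define $U$ by the final condition
\[
w(t)=\big(u(z_1(t)),0,\dots,0\big).
\]
Then \eqref{eq:var1} follows from $\|\Theta(t)\|_\sigma\le\frac1{20}$ and \eqref{eq:sum}.

\emph{Step 3: higher derivatives.} Let $m(s)=e^{-\lambda(t-s)/4}$. We claim that, for $k\ge1$ and $0\le s\le t$,
\begin{equation}\label{eq:ind}
\|\nabla_U^{k-1}z'(s)\|_\sigma\le C_k\,m(s),\qquad\|\nabla_U^k\Theta(s)\|_{\bar\sigma}\le C_k\,m(s).
\end{equation}
The first bound for $k=1$ follows from (b). Assume the first bound up to order $k$ and the second one up to order $k-1$.

Every term in a derivative of \eqref{eq:A} contains a derivative of one of the particles on which it depends. Hence $\|\nabla_U^l\sA\|_{\bar\sigma}\le Cm$ for $1\le l\le k$. The commutator of $\nabla_s$ and $\nabla_U$ is block diagonal, its $j$th block being the curvature of $\nabla$ evaluated at $(\dot z_j,z_j')$. This commutator and its first $k-1$ derivatives along $U$ also have $\bar\sigma$-norm at most $Cm$.

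We differentiate \eqref{eq:ric} $k$ times. Then $\Xi=\nabla_U^k\Theta$ solves the equation in (a) with a source of $\bar\sigma$-norm at most $Cm$, and $\|\Xi(0)\|_{\bar\sigma}\le Cm(0)$. Since $m$ is increasing, (a) gives the second bound at order $k$.

Next, $\nabla_U^kw$ solves the equation in (b) with a source of $\sigma$-norm at most $Cm$. Its final value is $(\nabla_U^k[u(z_1(t))],0,\dots,0)$, which is bounded by the induction hypothesis. Since $\lambda/2>\lambda/4$, (b) gives $\|\nabla_U^kw\|_\sigma\le Cm$. As $z'=w+\Theta w$, this is the first bound at order $k+1$. So \eqref{eq:ind} holds. With \eqref{eq:sum}, it bounds the first term of \eqref{eq:var2}.

\emph{Step 4: the divergence.} Let $\pi^+$ be the projection on $\bigoplus_j\cE^+$. The differential of the flow at time $s$, followed by $\pi^+$, is an isomorphism on $T\mathcal S$. Let $\Omega_s$ be the pull-back of the Euclidean volume by this isomorphism, and $\mathsf J_s$ its density with respect to the uniform measure. By Liouville's formula,
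\[
\log\mathsf J_t=\sum_j\ell(z_j(0))+\int_0^t\sum_j\tr\sM_{jj}(s)\,ds
\]
for a smooth function $\ell$ on $P$. By Step 3, $\|\nabla_U^k\sM\|_{\bar\sigma}\le C_km$ for $k\ge1$. Using \eqref{eq:sum} and $\int_0^tm\le4/\lambda$, we get $|U^k\log\mathsf J_t|\le C_k$ for $k\ge1$.

At time $t$, the divergence of $U$ with respect to $\Omega_t$ is the trace of the map which sends $w\in\bigoplus_j\cE^+$ to $\pi^+(\nabla_{\hat w}z'+\mathsf T(z',\hat w))$, where $\hat w=w+\Theta w$. Since $\nabla$ commutes with $\pi^+$ and $\pi^+z'=(u(z_1),0,\dots,0)$, this divergence equals
\[
\tr\big[\nabla u(z_1)\circ(1+\Theta_{11})\big]+\sum_j\tr\big[\pi^+\mathsf T\big(z_j',(1+\Theta_{jj})\,\cdot\,\big)\big].
\]
By \eqref{eq:ind} and \eqref{eq:sum}, it is bounded together with its derivatives along $U$. Finally, $\dv U$ is this quantity minus $U\log\mathsf J_t$. This proves \eqref{eq:var2}. The last assertion follows from the symmetry of Lemma~\ref{lem:split} under $\cX\to-\cX$.
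\end{proof}

\subsection{Regularity of the marginals}

We now fix $\delta$. We relabel the particles by an independent uniform random permutation. This does not change $F^N$ or $J^N$, and it makes the law of $(z_1,\dots,z_N)$ symmetric. We write $\EE_t$ for the expectation of a function of the configuration at time $t$.

We choose finitely many small charts of $P$ and cut-off functions $\chi_\alpha$ supported in them, with $\sum_\alpha\chi_\alpha^2=1$. Any smooth function can be written
\begin{equation}\label{eq:fourier}
B=\sum_\alpha\int_{\R^\nu}\hat B_\alpha(\xi)\,\mathbf e_{\alpha\xi}\,d\xi,\qquad
\mathbf e_{\alpha\xi}(z)=\chi_\alpha(z)\,e^{i\xi\cdot z},
\end{equation}
where $\hat B_\alpha$ is the Fourier transform of $\chi_\alpha B$. We view $\xi$ as a covector at the centre of the chart. We denote by $|\xi|$ its norm and by $\xi^+,\xi^0,\xi^-$ its restrictions to the three summands there. We call $(\alpha,\xi)$ an \emph{unstable frequency} if $|\xi^+|\ge|\xi|/2$. Otherwise $|\xi^0|\ge|\xi|/2$ or $|\xi^-|\ge|\xi|/2$.

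If the charts are small enough, the norm of $\xi$ is at most $\frac32|\xi|$ throughout its chart. Moreover, in each of the three cases there is a section $u$ of the corresponding summand such that
\begin{equation}\label{eq:u}
|u|\le1,\qquad \xi(u)\ge\tfrac25|\xi|\quad\text{on the support of }\chi_\alpha .
\end{equation}
We take for $u$ a constant combination of a local orthonormal frame, multiplied by a cut-off. Its derivatives are then bounded uniformly in $\xi$.

\begin{proposition}[Decay at unstable frequencies]\label{prop:reg}
Let $m\le N$ and $t\ge t_0$. Suppose that $(\alpha_i,\xi_i)$ is unstable for an index $i$ such that $|\xi_i|=\max_{j\le m}|\xi_j|$. Then, for every $l$,
\[
\Big|\EE_t\prod_{j=1}^m\mathbf e_{\alpha_j\xi_j}(z_j)\Big|\le C_{l,m}\,(1+|\xi_i|)^{-l}.
\]
\end{proposition}

\begin{proof}
We may assume $i=1$ and $|\xi_1|\ge1$, and we condition on the permutation. The expectation is then the integral over $\mathcal S$ of $b\,e^{i\Psi}$, with $b=\prod_j\chi_{\alpha_j}(z_j(t))$ and $\Psi=\sum_j\xi_j\cdot z_j(t)$. Let $u$ satisfy \eqref{eq:u} for $\xi_1$, and let $U$ be given by Lemma~\ref{lem:var}. On the support of $b$, \eqref{eq:var1} gives
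\[
U\Psi\ge\big(\tfrac25-\tfrac32\cdot\tfrac1{10}\big)|\xi_1|=\tfrac14|\xi_1|,
\]
and \eqref{eq:var2} gives $|U^k\Psi|\le C_k|\xi_1|$ and $|U^kb|\le C_k$ for $k\ge1$. An integration by parts on the closed manifold $\mathcal S$ replaces $b$ by $i\dv(bU/U\Psi)$. By \eqref{eq:var2}, each of $l$ such operations gains a factor $|\xi_1|^{-1}$.
\end{proof}

\subsection{Properties of the free flow}

The flow of $\cX$ acts on functions by $(\cT_rB)(q,e,\zeta)=B(q,e,g_{v(e)r}\zeta)$. On centred functions, $\int_0^\infty\cT_r\,dr$ is formally the inverse of $-\cX$. The $C^1$ norm of $\cT_rB$ grows exponentially in general, so we measure $\cT_rB$ with the seminorms
\[
[B]_l=\sup_{\alpha,\xi}\frac{|\hat B_\alpha(\xi)|}{(1+|\xi|)^2}
+\sup_{(\alpha,\xi)\text{ not unstable}}(1+|\xi|)^l\,|\hat B_\alpha(\xi)| .
\]
They satisfy $[B]_l\le C\|B\|_{C^l}$. We set $\gamma=\frac13\gamma_0\min v$.

\begin{lemma}[Decay of centred functions]\label{lem:free}
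For each $l$ there is $l'$ such that, for every smooth centred $B$, every differential operator $\mathcal D$ of order at most one on $P$, and every $r\ge0$,
\[
[\mathcal D\,\cT_rB]_l\le C\,e^{-\gamma r}\,\|\mathcal D\|_{C^{l'}}\|B\|_{C^{l'}} .
\]
Here $\|\mathcal D\|_{C^{l'}}$ is the norm of the coefficients of $\mathcal D$.
\end{lemma}

\begin{proof}
After transposing $\mathcal D$, the Fourier coefficient to be estimated is
\[
c=\int_P(\cT_rB)\,b_\xi\,e^{-i\xi\cdot z}\,dq\,de\,d\zeta,
\]
where $b_\xi$ vanishes outside the support of $\chi_\alpha$ and $\|b_\xi\|_{C^k}\le C_k(1+|\xi|)$. By (A2) at fixed $(q,e)$,
\begin{equation}\label{eq:c1}
|c|\le C(1+|\xi|)^2e^{-3\gamma r}.
\end{equation}
We claim that, if $(\alpha,\xi)$ is not unstable, then for every $k$
\begin{equation}\label{eq:c2}
|c|\le C_k(1+r)^k(1+|\xi|)^{1-k}.
\end{equation}
This is clear for $r\le t_0$. Let $r\ge t_0$.

If $|\xi^0|\ge|\xi|/2$, we integrate by parts $k$ times along a constant combination of $X$, $\partial_e$, $\partial_q$ satisfying \eqref{eq:u}. The fields $X$ and $\partial_q$ commute with $\cT_r$, and $\partial_e\cT_r=\cT_r(\partial_e+rv'X)$. This gives \eqref{eq:c2}.

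If $|\xi^-|\ge|\xi|/2$, we use the invariance of the measure to write $c=\int B\;\cT_{-r}(b_\xi e^{-i\xi\cdot z})$, and we integrate over the spheres $S_xM$ first. On each sphere we argue as in Proposition~\ref{prop:reg}, using Lemma~\ref{lem:var} for the reversed flow with $N=1$ and $\eps=0$. The derivatives of the additional factor $B(z(0))$ along $U$ are bounded by \eqref{eq:var2} at $s=0$. This gives \eqref{eq:c2} again.

The lemma follows from \eqref{eq:c1} and from the geometric mean of \eqref{eq:c1} and \eqref{eq:c2}, with $k=2l+3$.
\end{proof}

\subsection{Hilbert expansion of the hierarchy}

Let $B$ be a smooth function of $z_1,\dots,z_m$, with $m<N$. A superscript $i$ indicates that an operator acts on $z_i$. The symmetry of the law gives the BBGKY hierarchy
\[
\frac{d}{dt}\EE_tB=\EE_t\Big[\sum_{i\le m}\cX^iB+\eps\,\cB B+\frac\eps N\,\cB'B\Big],
\]
where
\[
\cB=\sum_{i\le m}\cL^i_{K(q_i-q_{m+1})},\qquad
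\cB'=\sum_{i,j\le m}\Big(\cL^i_{K(q_i-q_j)}-\cL^i_{K(q_i-q_{m+1})}\Big).
\]
Letting $\cT_r$ act on all the variables, we obtain for $0\le T\le t$
\begin{equation}\label{eq:duh}
\EE_tB=\EE_{t-T}[\cT_TB]+\eps\int_0^T\EE_{t-r}\big[(\cB+N^{-1}\cB')\,\cT_rB\big]\,dr .
\end{equation}
From now on $T=3\gamma^{-1}\log(1/\eps)$, so that $e^{-\gamma T}=\eps^3$.

We always expand $K$, and any smooth function of the slow variables of several particles, in Fourier series. If $B=\prod_iB_i(z_i)$, the integrand of \eqref{eq:duh} then becomes a rapidly convergent sum of products. In each of them one factor is differentiated once, and the others are multiplied by slow functions. In particular, \emph{at most one factor ceases to be centred}.

\begin{proposition}[Order of a product]\label{prop:order}
Let $0\le k\le m$ and $\eta>0$. There are $l$ and $C$ such that, for $N\ge m+k$, $t\ge t_0+kT$, and all smooth $B_1,\dots,B_m$ of which at least $k$ are centred,
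\[
\Big|\EE_t\prod_{i=1}^mB_i(z_i)\Big|\le C\,\eps^{k-\eta}\prod_{i=1}^m[B_i]_l .
\]
For $k=0$ the factor $\eps^{-\eta}$ can be omitted.
\end{proposition}

\begin{proof}
We insert \eqref{eq:fourier} for each factor and put $R=\max_i|\xi_i|$. If a frequency of size $R$ is unstable, we use Proposition~\ref{prop:reg}. If it is not, we use the second term in $[\,\cdot\,]_l$. In both cases
\begin{equation}\label{eq:integrand}
\prod_i|\hat B_{i,\alpha_i}(\xi_i)|\;\Big|\EE_t\prod_i\mathbf e_{\alpha_i\xi_i}(z_i)\Big|\le C\,(1+R)^{2m-l}\prod_i[B_i]_l .
\end{equation}
This is integrable when $l>m(\nu+2)$, which proves the case $k=0$.

Let $k\ge1$, and assume the result for $k-1$ and all $m$ and $\eta$. We first show that, for some $l_1$,
\begin{equation}\label{eq:smooth}
\Big|\EE_t\prod_iB_i(z_i)\Big|\le C\,\eps^{k-\eta/2}\prod_i\|B_i\|_{C^{l_1}} .
\end{equation}
By multilinearity, we may assume that each factor is either slow or centred. We apply \eqref{eq:duh}. Slow factors are invariant under $\cT_r$, and centred ones are estimated by Lemma~\ref{lem:free}. By the case $k=0$, the first term of \eqref{eq:duh} is $O(e^{-k\gamma T})=O(\eps^{3k})$. Each product in the integrand has at least $k-1$ centred factors, and at least one factor with seminorms $O(e^{-\gamma r})$. By the induction hypothesis, the integrand is $O(\eps^{k-1-\eta/2}e^{-\gamma r})$. This proves \eqref{eq:smooth}.

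We now define $\Lambda$ by $\Lambda^{m(l_1+\nu+2)}=\eps^{-\eta/2}$. We write $B_i=B_i^\flat+B_i^\sharp$ by splitting \eqref{eq:fourier} into $|\xi|\le\Lambda$ and $|\xi|>\Lambda$. Let $p$ be arbitrary, let $l$ be large in terms of $p$, and normalize $[B_i]_l=1$. By \eqref{eq:integrand}, replacing every $B_i$ by $B_i^\flat$ changes the expectation by $O(\Lambda^{-p})$.

If $B_i$ is centred, then $\langle B_i^\flat\rangle=-\langle B_i^\sharp\rangle$ is $O(\Lambda^{-p})$ uniformly. Indeed, at unstable frequencies $\langle\mathbf e_{\alpha\xi}\rangle$ decays faster than any power of $|\xi|$, because the section $u$ in \eqref{eq:u} is tangent to $SM$. At the other frequencies, $\hat B_{i,\alpha}$ is $O(|\xi|^{-l})$.

Since $\|B_i^\flat\|_{C^j}\le C\Lambda^{j+\nu+2}$ for all $j$, we may subtract these averages at the cost of an error $O(\Lambda^{m(\nu+2)-p})$. By \eqref{eq:smooth} and the choice of $\Lambda$, the remaining expectation is $O(\eps^{k-\eta})$. For $p$ large, the errors are $O(\eps^k)$.
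\end{proof}

\subsection{The constitutive law}

Let $R_\tau=J^N_\tau-J_{F^N_\tau}$ and $t_\eps=t_0+3T$.

\begin{proposition}[Laws of Fick and Ohm]\label{prop:law}
For each $\eta>0$ there are $k\ge2$ and $C$ such that, if $N\ge\eps^{-2}$,
\[
\sup_{\tau\ge\eps^2t_\eps}\EE\,\|R_\tau\|_{-k+1}^2\le C\Big(\eps^{1-\eta}+\frac1{N\eps^2}\Big).
\]
\end{proposition}

\begin{proof}
Fix a smooth real test field $\varphi$ and a time $t=\tau/\eps^2\ge t_\eps$. The function $A=v\,a\cdot\varphi$ is centred, and $J^N_\tau(\varphi)=(\eps N)^{-1}\sum_iA(z_i)$. By \eqref{eq:avL} and \eqref{eq:GK},
\[
j_r(y,q'):=\big\langle\cL_{K(q-q')}\cT_rA\big\rangle
=\rho^{-1}\big(\nabla_q+K(q-q')\,\partial_e\big)\cdot\big(\rho\,v^2\,\Gamma(vr)\,\varphi\big).
\]
By (A2) applied to the functions $X^la$, all the derivatives of $j_r$ are $O(e^{-\gamma r})$. Let $j=\int_0^\infty j_r\,dr$. Since $\int_0^\infty v\,\Gamma(vr)\,dr=D$, comparison with \eqref{eq:J} gives
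\[
J_{F^N_\tau}(\varphi)=\frac1{N^2}\sum_{i,i'}j(y_i,q_{i'}).
\]
We expand the square of $R_\tau(\varphi)$. The terms with a repeated particle index contribute $O(N^{-1}\eps^{-2})$. Thus, with $Q=\EE_t[j(y_1,q_3)\,j(y_2,q_4)]$,
\begin{equation}\label{eq:square}
\EE\,R_\tau(\varphi)^2=\eps^{-2}\,\EE_t[A(z_1)A(z_2)]-2\eps^{-1}\,\EE_t[j(y_1,q_3)A(z_2)]+Q+O\Big(\frac1{N\eps^2}\Big).
\end{equation}

\emph{First order.} Let $G=G(y_1,q_3)$ be smooth and $0\le r\le T$. We claim that, for some $l$,
\begin{equation}\label{eq:first}
\EE_{t-r}\big[G\,\cT_rA(z_2)\big]=\eps\int_r^T\EE_t\big[G\,j_s(y_2,q_4)\big]\,ds+O\big(\eps^{2-\eta}\|G\|_{C^l}\big).
\end{equation}
We apply \eqref{eq:duh} between the times $t-T$ and $t-r$. At these times Proposition~\ref{prop:order} is available for $k\le2$. The boundary term and the term containing $\cB'$ are $O(\eps^3)$, because $1/N\le\eps^2$. Next,
\[
\cB\big(G\,\cT_sA\big)=G\,j_s+G\,\big(\cL^2_{K(q_2-q_4)}\cT_sA-j_s\big)+(\cB G)\,\cT_sA .
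\]
The last two terms are sums of products with a centred factor, whose seminorms are $O(e^{-\gamma s})$ by Lemma~\ref{lem:free}. Their expectations are therefore $O(\eps^{1-\eta}e^{-\gamma s})$. The first term depends only on slow variables, which move with speed $O(\eps)$. Evaluating it at time $t$ rather than $t-s$ causes an error $O(\eps se^{-\gamma s})$. This proves \eqref{eq:first}.

Taking $r=0$ and $G=j(y_1,q_3)$, and using $\int_0^Tj_s\,ds=j+O(\eps^3)$, we find
\begin{equation}\label{eq:E1}
\EE_t[j(y_1,q_3)A(z_2)]=\eps\,Q+O(\eps^{2-\eta}).
\end{equation}

\emph{Second order.} By \eqref{eq:duh} and the symmetry between particles $1$ and $2$,
\[
\EE_t[A(z_1)A(z_2)]=2\eps\int_0^T\EE_{t-r}\Big[\big(\cL_{K(q_1-q_3)}\cT_rA\big)(z_1)\;\cT_rA(z_2)\Big]\,dr+O(\eps^3).
\]
We replace the first factor in the integrand by its average $j_r(y_1,q_3)$. The difference has two centred factors, so its expectation is $O(\eps^{2-\eta}e^{-\gamma r})$. We then use \eqref{eq:first} with $G=j_r(y_1,q_3)$ and obtain
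\[
\EE_t[A(z_1)A(z_2)]=2\eps^2\iint_{0\le r\le s\le T}\EE_t\big[j_r(y_1,q_3)\,j_s(y_2,q_4)\big]\,dr\,ds+O(\eps^{3-\eta}).
\]
The integrand is symmetric in $(r,s)$, since the law is symmetric. Hence
\begin{equation}\label{eq:E2}
\EE_t[A(z_1)A(z_2)]=\eps^2\,Q+O(\eps^{3-\eta}).
\end{equation}

When \eqref{eq:E1} and \eqref{eq:E2} are inserted in \eqref{eq:square}, the terms in $Q$ cancel. Only finitely many derivatives of $\varphi$ have been used. So, for some $l$,
\[
\EE\,R_\tau(\varphi)^2\le C\Big(\eps^{1-\eta}+\frac1{N\eps^2}\Big)\|\varphi\|_{C^l}^2 .
\]
We apply this to the trigonometric basis of $\T^d\times\T_e$ and sum by Minkowski's inequality. This gives the result for $k>l+d+2$.
\end{proof}

\subsection{Stability of the macroscopic model and end of the proof}

\begin{lemma}[The modified macroscopic model]\label{lem:stab}
For periodic $v$, Eq.~\eqref{eq:weak} has a unique global solution $F$ for each initial probability measure on $\T^d\times\T_e$. It is the law of a diffusion process with generator $\cG_{F_\tau}$. Let $F'$ be a weakly continuous family of probability measures such that $\frac{d}{d\tau}F'_\tau(\psi)=F'_\tau(\cG_{F'_\tau}\psi)+r_\tau(\psi)$ for all smooth $\psi$. Then, for $k\ge2$,
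\begin{equation}\label{eq:stab}
\sup_{\tau\le\tau_*}\|F'_\tau-F_\tau\|_{-k}\le C\Big(\|F'_0-F_0\|_{-k}+\int_0^{\tau_*}\|r_\tau\|_{-k}\,d\tau\Big).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\cG_F$ is the sum of the squares of the components of $\sqrt v\,D^{1/2}\tn_F$, plus a vector field. These fields are bounded in every $C^l$, uniformly over probability measures $F$. Hence, for any weakly continuous path $F_s$, there is a smooth stochastic flow with generator $\cG_{F_s}$, whose derivatives have bounded moments on bounded time intervals \cite{Ku}. It provides a solution of $\partial_s\psi_s+\cG_{F_s}\psi_s=0$, $\psi_\tau=\psi$, such that $\|\psi_s\|_{C^k}\le C\|\psi\|_{C^k}$ for $s\le\tau\le\tau_*$. Since $V$ is smooth,
\[
\|(\cG_{F'}-\cG_F)\psi\|_\infty\le C\,\|F'-F\|_{-k}\|\psi\|_{C^2}.
\]
If $F$ is a solution, we have
\[
(F'_\tau-F_\tau)(\psi)=(F'_0-F_0)(\psi_0)+\int_0^\tau\Big[F'_s\big((\cG_{F'_s}-\cG_{F_s})\psi_s\big)+r_s(\psi_s)\Big]\,ds .
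\]
Gronwall's lemma gives \eqref{eq:stab} and uniqueness. Now consider the map which sends a path $F$ to the law of the diffusion with generator $\cG_{F_s}$. The same computation shows that its Picard iterates converge on every bounded interval. This gives existence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By the choice of $I$, the solution $F$ also solves the modified equation on $[0,\tau_*]$. Let $k$ be given by Proposition~\ref{prop:law}. For the modified particle system, we set
\[
\Delta=\|F^N_0-F_0\|_{-k}+\int_0^{\tau_*}\|R_\tau\|_{-k+1}\,d\tau .
\]
We always have $\|R_\tau\|_{-k+1}\le C/\eps$. So the times $\tau\le\eps^2t_\eps$ contribute $O(\eps\log(1/\eps))$ to $\Delta$, and Proposition~\ref{prop:law} gives $\EE\Delta^2\le C\theta^2$.

By \eqref{eq:cont}, $F^N$ satisfies the assumption of Lemma~\ref{lem:stab} with $r_\tau(\psi)=R_\tau(\tn_{F^N_\tau}\psi)$, and $\|r_\tau\|_{-k}\le C\|R_\tau\|_{-k+1}$. Also, $\|J_{F'}-J_F\|_{-k-1}\le C\|F'-F\|_{-k}$ by \eqref{eq:J}. Therefore
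\begin{equation}\label{eq:conv}
\sup_{\tau\le\tau_*}\|F^N_\tau-F_\tau\|_{-k}+\int_0^{\tau_*}\|J^N_\tau-J_{F_\tau}\|_{-k-1}\,d\tau\le C\Delta .
\end{equation}

It remains to remove the modification. We lift the energies $e_i$ to $\R$ and put $\Phi^N(\tau,\cdot)=\Phi_{F^N_\tau}$. By \eqref{eq:newton},
\[
\frac{d}{d\tau}\big[e_i+\Phi^N(\tau,q_i)\big]=(\partial_\tau\Phi^N)(\tau,q_i),\qquad
\partial_\tau\Phi^N(\tau,q)=J^N_\tau\big(K(q-\cdot)\big).
\]
Likewise, $\partial_\tau\Phi(\tau,q)=J_{F_\tau}(K(q-\cdot))$. So \eqref{eq:conv} yields
\[
\sup_{\tau\le\tau_*}\|\Phi^N-\Phi\|_\infty+\int_0^{\tau_*}\|\partial_\tau\Phi^N-\partial_\tau\Phi\|_\infty\,d\tau\le C\Delta .
\]
All the particles start in the set \eqref{eq:init}. It follows that
\[
\underline e(\tau)-C\Delta\le e_i\le\overline e(\tau)+C\Delta\qquad\text{for all }i\le N\text{ and }\tau\le\tau_* .
\]
Hence there is $c>0$ such that, on the event $\{\Delta\le c\}$, no energy leaves $I$ before $\tau_*$. On this event the modified trajectory is the trajectory of \eqref{eq:H}, which therefore satisfies \eqref{eq:conv}. (For distributions supported in $\T^d\times I$, the dual norms on the line and on the circle are equivalent.) Chebyshev's inequality for $\Delta$ now gives \eqref{eq:main}.
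\end{proof}

\section{Summary and outlook}
\label{sec:summary}

We have obtained the SHE model with self-consistent field, and the constitutive law for its current, from an isolated Hamiltonian system in a single diffusive limit. The main tool is a regularity property of the marginals which holds for all times and all numbers of particles. It allows the geodesic vector field to be inverted within a Hilbert expansion.

Several questions remain open. One would like to go beyond the time $\tau_c$, or to start from a local Maxwellian. Both require a control of slow particles. The Coulomb potential and the Lorentz gas with hard obstacles are not covered either, because Lemma~\ref{lem:var} uses the smoothness of the dynamics. Finally, a short-range interaction should lead to local thermal equilibrium, and hence to Fourier's law. Our argument does not apply to such an interaction if its strength is fixed.

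\appendix
\section{Proof of Proposition~\ref{prop:exist}}

(i) We modify $v$ outside a compact interval $I$ as in Section~\ref{sec:prelim}. We consider the diffusion process of Lemma~\ref{lem:stab}, with its energy lifted to $\R$. The function $H=e+\Phi(\tau,q)$ satisfies $\tn_{F_\tau}H=0$. So It\^o's formula gives $dH=\partial_\tau\Phi\,d\tau$, and $\underline e(\tau)\le e\le\overline e(\tau)$ almost surely. As long as this range lies in $I$, the law of the process solves the original equation. Since $\underline e(0)>0$, this gives local existence. Conversely, on a compact time interval any solution solves the modified equation if $I$ is large enough. This gives uniqueness and the bound on the support.

From \eqref{eq:J} we get $\|\partial_\tau\Phi\|_\infty\le C\,F_\tau(v+1/v)$. Suppose that $\tau_c<\infty$ and that $\underline e$ is bounded away from zero on $[0,\tau_c)$. Conservation of energy then bounds $\partial_\tau\Phi$, and hence $\overline e$. A single interval $I$ can be used up to $\tau_c$, and the solution extends beyond $\tau_c$ with $\underline e>0$. This is a contradiction.

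(ii) Take $\beta$ so small that $|V|\le h_-/4$, and set $b(\tau)=\|\partial_\tau\Phi(\tau,\cdot)\|_{C^1}$. We work on an interval $[0,\tau_1]\subset[0,\tau_c)$ such that $\int_0^{\tau_1}b\le h_-/4$. There $\underline e\ge h_-/2$, and on the support of $F_\tau$ the function $H$ takes its values in $I'=[\frac34h_-,h_++\frac14h_-]$. For a test function $\psi(q,H)$, Eq.~\eqref{eq:weak} becomes
\begin{equation}\label{eq:Hvar}
\frac{d}{d\tau}F_\tau(\psi)=F_\tau\big(\mathcal A_\tau\psi+\partial_\tau\Phi\,\partial_H\psi\big),\qquad
\mathcal A_\tau=\rho^{-1}\nabla_q\cdot(\rho\,v\,D\,\nabla_q),
\end{equation}
where $\rho$ and $v$ are evaluated at $H-\Phi(\tau,q)$.

For $H\in I'$, the operator $\mathcal A_\tau$ is self-adjoint in $L^2(\rho\,dq)$. It is uniformly elliptic by Lemma~\ref{lem:D}, and its coefficients are uniformly smooth in $(q,H)$. So its spectrum lies in $\{0\}\cup(-\infty,-2\mu]$ for some $\mu>0$ independent of $\tau$, $H$ and $\beta$.

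Let $W$ be a translate of $V$ or of a first derivative of $V$, and put $\psi_r=\mathcal A_\tau e^{r\mathcal A_\tau}W$. Then
\[
\|\psi_r\|_{C^2(\T^d\times I')}\le C|\beta|\,e^{-\mu r}.
\]
For $r\le1$ this is parabolic regularity. For $r\ge1$ it follows from the formula $\psi_r=\frac1{2\pi i}\int ze^{rz}(z-\mathcal A_\tau)^{-1}W\,dz$, taken along the rays $-\mu+e^{\pm3\pi i/4}\R_+$. On these rays the resolvent and its derivatives in $H$ are polynomially bounded in Sobolev spaces.

Applying \eqref{eq:Hvar} to $\psi_{\tau-s}$, we obtain
\[
F_\tau(\mathcal A_\tau W)=F_0(\psi_\tau)+\int_0^\tau F_s\Big(\big(\mathcal A_s-\mathcal A_\tau+\partial_s\Phi\,\partial_H\big)\psi_{\tau-s}\Big)\,ds .
\]
As $W$ varies, the left-hand side runs through the values of $\partial_\tau\Phi$ and, up to sign, of its first derivatives. The coefficients of $\mathcal A_s-\mathcal A_\tau$ are bounded by $C\int_s^\tau b$. After exchanging the order of integration, we get
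\[
b(\tau)\le C|\beta|\Big(e^{-\mu\tau}+\int_0^\tau e^{-\mu(\tau-s)}\,b(s)\,ds\Big).
\]
Thus $\int_0^{\tau_1}b\le C|\beta|\,(1+\int_0^{\tau_1}b)$, which gives $\int_0^{\tau_1}b\le h_-/8$ for small $\beta$. By continuity, this bound holds for all $\tau_1<\tau_c$. So $\underline e\ge h_-/2$ on $[0,\tau_c)$, and $\tau_c=\infty$ by (i).\qed

\end{document}
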